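# Independent sets in the middle two layers, down to the critical fugacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Balogh, Garcia and Li expanded the independence polynomial of the $d$-regular middle layers graph for fugacities $\lambda\ge C\log d/d^{1/3}$. The best known range was $\lambda\ge C\log^2d/d^{1/2}$. We prove the expansion whenever $\lambda$ is bounded and $\lambda d\to\infty$. We also prove that the full cluster expansion converges absolutely for $\lambda\ge C\log d/d$, which is optimal up to the constant. Finally, we show that the sharp threshold for a random independent set to favour one layer is $\lambda=(e+o(1))/d$. All three results also hold for the hypercube.

## 1. Introduction

Let $B_d$ be the graph induced by the two middle layers of $\{0,1\}^{2d-1}$, and let $Q_d$ be the $d$-dimensional hypercube. Throughout, $G$ is either $B_d$ or $Q_d$, and $d$ is large. The graph $G$ is $d$-regular and bipartite. Its sides $X,Y$ have size $N=\binom{2d-1}{d}$ or $N=2^{d-1}$, respectively.

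Let $Z=\sum_I\lambda^{|I|}$, summed over independent sets, and let $\mu(I)=\lambda^{|I|}/Z$ be the hard-core measure. Put
$$K=\lambda d,\qquad q=\frac1{1+\lambda},\qquad p=1-q,\qquad \beta=\log(1+\lambda).$$
Writing $N(A)$ for the neighbourhood of $A$, define
$$\Xi(z)=\sum_{A\subseteq X}z^{|A|}q^{|N(A)|},\qquad L_j=\lambda^j\,[z^j]\log\Xi(z).$$
Then $Z=(1+\lambda)^N\Xi(\lambda)$.

We use the polymer model of [1]. A set $A\subseteq X$ is *2-linked* if it is connected in the square of $G$. Its *closure* is $[A]=\{x\in X:N(x)\subseteq N(A)\}$, and its weight is $w(A)=\lambda^{|A|}q^{|N(A)|}$. A *polymer* is a nonempty 2-linked set with $|[A]|\le N/2$. Two polymers are *compatible* if their union is not 2-linked.

Let $\Xi_{\mathcal P}$ be the sum of $\prod w(A)$ over families of pairwise compatible polymers. Let $\sum_\Gamma w(\Gamma)$ be the cluster expansion of $\log \Xi_{\mathcal P}$, as in [1, §4]. For fixed $j$ and large $d$, the restriction on closures is vacuous for sets of size at most $j$. So $L_j$ is the total weight of the clusters of size $j$, exactly as in [1].

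### Previous results

Balogh, Garcia and Li [1, Theorem 5.1] proved that for $G=B_d$, fixed $k$, and bounded $\lambda\ge C\log d/d^{1/3}$,
$$Z=2(1+\lambda)^N\exp\Big(\sum_{j=1}^kL_j+\varepsilon_k\Big),\tag{1}$$
where $|\varepsilon_k|=O(Nd^{11k+9}q^{d(k+1)-3(k+1)^2/2})$. They followed the treatment of $Q_d$ by Jenssen and Perkins [7], which rests on the container lemmas of Sapozhenko [14] and Galvin [4].

Jenssen, Malekshahian and Park [6] extended the container lemma to $\lambda\ge C\log^2d/d^{1/2}$. This gives the expansion in that range for $Q_d$ and, as they note, for $B_d$. They conjectured that a container lemma holds down to $1/d$, up to logarithmic factors [6, Conjecture 1.3].

Hadas and Peled [5] proved long-range order for $\lambda\ge C\log d/d$ on $Q_d$, through a general criterion for regular bipartite graphs. They also bound $\log Z$, but do not obtain the expansion (1). In the other direction, Weitz's theorem [16] excludes long-range order for $\lambda\le(e-o(1))/d$.

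### New results

**Theorem 1 (expansion).** Fix an integer $k\ge0$ and $\Lambda>0$. Uniformly for $1/d\le\lambda\le\Lambda$, formula (1) holds with
$$|\varepsilon_k|=O\!\left(\frac{N\lambda\,(\lambda d)^{2k}}{(1+\lambda)^{d(k+1)}}\right).$$

Each further term improves this bound by a factor $K^2q^d$. Thus (1) is an asymptotic expansion whenever $\lambda d\to\infty$, however slowly. For bounded $\lambda d$ the estimate is trivial, and that regime is described by Theorem 3.

**Theorem 2 (convergence).** There is an absolute constant $C_0$ such that the following hold for all $\lambda\ge C_0\log d/d$.

(a) For every $v\in X$, summing over polymers,
$$\sum_{A\ni v}w(A)(1+\lambda)^{|N(A)|/(32d)}\le d^{-5}.$$

(b) The cluster expansion converges absolutely, and
$$Z=\big(2+O(e^{-N/d^4})\big)(1+\lambda)^N\exp\Big(\sum_\Gamma w(\Gamma)\Big).$$

In contrast, the cluster expansion does not converge absolutely for $1/d\le\lambda\le\log d/(2d)$.

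Part (a) implies the bound conjectured in [6] for these two graphs, for sets whose closure has size at most $N/2$.

For $\kappa>0$, consider the system
$$a=\kappa e^{-a'},\qquad a'=\kappa e^{-a}.\tag{2}$$
It has a unique diagonal solution $(a_0,a_0)$. If $a-a'=2t>0$, then (2) is equivalent to
$$a=\frac{te^t}{\sinh t},\qquad a'=\frac{te^{-t}}{\sinh t},\qquad \log\kappa=\log\frac t{\sinh t}+t\coth t.$$
The last expression has derivative $1/t-t/\sinh^2t>0$ and increases from $1$ to $\infty$. So for $\kappa>e$ there are exactly two further solutions $(a_\pm,a_\mp)$, with $a_-<a_0<a_+$. For $\kappa\le e$ there are none, and we set $a_-=a_+=a_0$.

**Theorem 3 (sharp threshold).** Suppose $\lambda d\to\kappa\in(0,\infty]$. Let $I\sim\mu$, and let $n_-\le n_+$ be the two numbers $|I\cap X|$ and $|I\cap Y|$. If $\kappa<\infty$, then
$$\frac dN\,(n_-,n_+)\longrightarrow(a_-,a_+)\quad\text{in probability}.$$
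If $\kappa=\infty$, then $n_-/n_+\to0$ in probability. In particular, $I$ is asymptotically balanced if and only if $\kappa\le e$.

This removes the logarithm from the Hadas–Peled bound on the critical fugacity of the hypercube, and determines the constant.

### Methods

For Theorem 2 we replace Sapozhenko's parameter $|N(A)|-|[A]|$ by a Dirichlet energy, similar to the roughness used in [5]. We then bound the weight inside a container by Finner's inequality. Containers are combined with Shearer-type inequalities in a related way in [11].

For Theorem 3 we reveal a sparse random set of vertices, using the pinning method of [9, 12]. The main new step shows that if the conditional measures had many interfaces, then rewiring copies of $G$ would produce a lift with too large a partition function.

Theorem 1 combines these two arguments with equations of Kirkwood–Salsburg type.

## 2. Preliminaries

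Let $P$ be the adjacency matrix of $G$ divided by $d$. We use three properties of $G$.

**(G1)** The automorphism group is transitive on ordered pairs of adjacent vertices. Distinct vertices have at most two common neighbours.

**(G2)** The eigenvalues $\pm1$ of $P$ are simple, and all others have modulus at most $1-1/d$. Indeed, the eigenvalues are $\pm i/d$ ($1\le i\le d$) for $B_d$, and $1-2i/d$ ($0\le i\le d$) for $Q_d$. Consequently, at least $|W|/2$ edges leave any vertex set $W$ with $|W|\le N$.

**(G3)** For fixed $j$ we have $P^{2j}(u,v)=O(d^{-j})$. If $u\ne v$, then $P^{2j}(u,v)=O(d^{-j-1})$.

To see (G3), suppose $u$ and $v$ differ in $2i$ coordinates. A walk of length $2j$ between them flips at most $j-i$ other coordinates, so there are $O(d^{j-i})$ such walks.

We also use four published results.

**Finner's inequality [2].** Let $F_1,F_2,\dots$ be finitely many nonnegative functions of independent variables. If each variable affects at most $\psi$ of the functions, where $\psi\ge1$, then $\mathbb E\prod F_i\le\prod(\mathbb EF_i^\psi)^{1/\psi}$.

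**The Kotecký–Preiss theorem [8].** Let $\phi_1,\phi_2$ be nonnegative functions on polymers. Suppose that for every polymer $A$,
$$\sum_{A'\text{ incompatible with }A}w(A')e^{\phi_1(A')+\phi_2(A')}\le\phi_1(A).$$
Then the cluster expansion converges absolutely to $\log\Xi_{\mathcal P}$. Moreover, the sum of $|w(\Gamma)|\exp(\sum_{A'\in\Gamma}\phi_2(A'))$ over clusters containing a polymer incompatible with $A$ is at most $\phi_1(A)$.

**The FKG inequality [3].** Increasing functions are nonnegatively correlated under a log-supermodular measure on a finite distributive lattice. This applies to $\mu$ with the order in which $I\cap X$ increases and $I\cap Y$ decreases. It still applies after conditioning on the states of any vertices.

**Ruozzi's inequality [13].** An *$n$-lift* $\widetilde G$ of $G$ replaces each vertex by $n$ copies, and each edge by a perfect matching between the copies of its ends. Every $n$-lift satisfies $Z(\widetilde G)\le Z^n$. This is Ruozzi's theorem for binary models with log-supermodular factors, applied after complementing the variables on $Y$.

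## 3. Containers: proof of Theorem 2

For a polymer $A$, write $H=N(A)$, $g=|H|$ and $f=P1_H$. Define
$$\tau=\tau(A)=\sum_{x\in X}f(x)(1-f(x))=\langle1_H,(1-P^2)1_H\rangle .$$
Note that $d^2\tau$ is an integer and that $\sum_x f(x)=g$.

**Lemma 4.** Every polymer satisfies $\tau\ge g/(8d)$ and $\tau\ge\min(g/2,d^2/8)\ge d/2$.

*Proof.* If $g\le3N/4$, then (G2) gives $\tau\ge g(1-g/N)/d\ge g/(4d)$. If $g>3N/4$, then $|N(H)\setminus[A]|\ge N/4$, and each vertex of this set contributes at least $1/(2d)$ to $\tau$. This proves the first bound, and also the second when $g>d^3$.

For $g\le d^3$, Jensen's inequality for the spectral measure of $1_H$ and (G3) give
$$\big(\langle1_H,P^21_H\rangle/g\big)^4\le\langle1_H,P^81_H\rangle/g=O(gd^{-4})=o(1).$$
Hence $\tau\ge g/2$. ∎

Put $\psi=d/8$.

**Lemma 5.** Fix $v\in X$, $g$ and $\tau$. There is a family of $\exp(O(\tau\log d/d))$ pairs $(S,F)$ with the following property. Each polymer $A\ni v$ with parameters $g,\tau$ is assigned a pair such that $A\subseteq S\subseteq X$, $F\subseteq N(A)$, and either

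(i) $|S|\le g-\tau$, or

(ii) the subgraph between $S$ and $Y\setminus F$ has maximum degree at most $\psi$.

*Proof.* Steps 2–4 below adapt Sapozhenko's greedy refinement.

*Step 1.* Choose $R\subseteq H$ by retaining each vertex independently with probability $d^{-2}$, and put $h=d^2P^41_R$. Then $\mathbb E|R|\le8\tau/d$. Since $(1-t^4)^2\le2(1-t^2)$ on $[-1,1]$,
$$\mathbb E\|h-1_H\|_2^2\le\|(1-P^4)1_H\|_2^2+d^2\sum_{y\in H}P^8(y,y)\le2\tau+O(g/d^2)\le3\tau .$$
By Markov's inequality we can fix $R$ with $|R|\le24\tau/d$ and $\|h-1_H\|_2^2\le9\tau$. The set $F_0=\{y:h(y)\ge1/2\}$ then satisfies $|F_0\triangle H|\le36\tau$.

*Step 2.* Start with $F_0\cup N(v)$. While some $x\in A$ has more than $d/4$ neighbours outside the current set, add $N(x)$. Let $D_1$ consist of $v$ and the chosen vertices, so $|D_1|\le1+144\tau/d$. Put
$$F_1=F_0\cup N(D_1),\qquad S_1=\{x:|N(x)\cap F_1|\ge3d/4\}\supseteq A.$$
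A vertex of $S_1$ with $f<1/2$ has more than $d/4$ neighbours in $F_1\setminus H$, so there are at most $144\tau$ such vertices. The other vertices satisfy $1-f\le2f(1-f)$. Hence
$$\sum_{x\in S_1}(1-f(x))\le146\tau,\qquad |S_1|\le g+146\tau.$$

*Step 3.* Start with $S_1$. While the current set has size greater than $g-\tau$ and some $y\in Y\setminus H$ has more than $\psi$ neighbours in it, delete $N(y)$. The set $D_2$ of chosen vertices has size at most $1+147\tau/\psi$, and $S_2=S_1\setminus N(D_2)$ contains $A$.

If $|S_2|\le g-\tau$, output $(S_2,\varnothing)$ and put $D_3=\varnothing$. Otherwise $F_2=\{y:|N(y)\cap S_2|>\psi\}$ is contained in $H$, and
$$\tfrac78|H\setminus F_2|\le\sum_{x\in X\setminus S_2}f(x)=g-|S_2|+\sum_{x\in S_2}(1-f(x))\le147\tau.$$

*Step 4.* Start with $F_2$. While some $x\in A$ has more than $\psi$ neighbours outside the current set, add $N(x)$. The set $D_3$ of chosen vertices has size at most $168\tau/\psi$. Output
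$$F=F_2\cup N(D_3),\qquad S=\{x\in S_2:|N(x)\setminus F|\le\psi\}.$$
This pair satisfies (ii).

*Counting.* The output is determined by $(R,D_1,D_2,D_3)$. The union $D$ of these four sets contains $v$ and has size $O(\tau/d)$, since $\tau\ge d/2$.

Every vertex of $S_1\supseteq A$ is within distance 5 of $R\cup D_1$. Every vertex of $R\cup D_1$ is within distance 1 of $A$, and every vertex of $D_2$ has a neighbour in $S_1$. Since $A$ is 2-linked, $D$ is connected in the twelfth power of $G$.

A graph of maximum degree $\Delta$ has at most $(e\Delta)^n$ connected $n$-sets containing a given vertex. Given $D$, there are at most $16^{|D|}$ choices for the four sets. The bound follows. ∎

**Lemma 6.** If $\beta d\ge32$, the polymers assigned to any one pair in Lemma 5 have total weight at most $q^{\tau/2}$.

*Proof.* In case (i) the total is at most $(1+\lambda)^{|S|}q^g\le q^\tau$.

In case (ii), let $e(\cdot,\cdot)$ count edges between two sets, and put
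$$T=Y\setminus F,\qquad m=e(S,T)/d,\qquad m'=e(X\setminus S,F)/d,\qquad u=g-|F|.$$
Regularity gives $|S|-|F|=m-m'$. Any assigned polymer has $|N(A)\cap T|=u$, and
$$\tau\le\sum_{x\in S}(1-f(x))+\sum_{x\in X\setminus S}f(x)\le m+m'+u.$$
Let $\mathbf A$ contain each vertex of $S$ independently with probability $p$. The total weight is at most
$$q^{m'-m+u/2}\;\mathbb E\prod_{y\in T}q^{\frac12\mathbf 1[y\in N(\mathbf A)]}.$$

If $y\in T$ has $s\le\psi$ neighbours in $S$, the $\psi$-th moment of its factor is $q^{\psi/2}+(1-q^{\psi/2})q^s$. This expression is log-convex in $s$. It equals $1$ at $s=0$ and is at most $2q^{\psi/2}\le q^{\psi/4}$ at $s=\psi$. It is therefore at most $q^{s/4}$.

By (ii) and Finner's inequality, the expectation is at most $q^{dm/(4\psi)}=q^{2m}$. So the total weight is at most $q^{m+m'+u/2}\le q^{\tau/2}$. ∎

**Proof of Theorem 2.** For each $\tau$ there are at most $8d\tau$ possible values of $g$. If $C_0$ is large, Lemmas 4–6 give
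$$\sum_{A\ni v}w(A)e^{\beta\tau(A)/4}\le\sum_{\tau\in d^{-2}\mathbb Z,\ \tau\ge d/2}8d\tau\,e^{O(\tau\log d/d)-\beta\tau/4}\le d^{-5}.\tag{3}$$
Since $\tau\ge g/(8d)$, this proves (a).

*Convergence.* Take $\phi_1(A)=|A|/d^2$ and $\phi_2(A)=\beta\tau(A)/8$. Since $|A|\le g\le8d\tau$, we have $\phi_1\le\phi_2$. A polymer incompatible with $A$ contains one of at most $d^2|A|$ specified vertices, so (3) verifies the Kotecký–Preiss condition. Summing its conclusion over the singleton polymers gives
$$\sum_\Gamma|w(\Gamma)|\exp\Big(\frac\beta8\sum_{A\in\Gamma}\tau(A)\Big)\le N.\tag{4}$$

*Comparison with $Z$.* Let $\mathcal I_X$ consist of the independent sets $I$ for which every 2-linked component of $I\cap X$ is a polymer. Define $\mathcal I_Y$ symmetrically. Each family has total weight $(1+\lambda)^N\Xi_{\mathcal P}$. For any independent $I$, the set $[I\cap X]\cup[I\cap Y]$ is also independent, so it has size at most $N$. Hence $I\in\mathcal I_X\cup\mathcal I_Y$.

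Let $W$ be the total weight of those $I\in\mathcal I_X$ with $d|I\cap X|\ge|I\cap Y|$. Put $t=d^{-3}$ and multiply each such weight by $e^{t(d|I\cap X|-|I\cap Y|)}\ge1$. Summing over $I\cap Y$ gives
$$W\le(1+\lambda e^{-t})^N\sum_Aw(A)e^{2|N(A)|/d^2},$$
where $A$ ranges over unions of compatible polymers.

The summand factors over components, and each polymer has $2g/d^2\le\beta\tau/4$. By (3), the sum is at most $e^{N/d^5}$. Also $1+\lambda e^{-t}\le(1+\lambda)e^{-pt/2}$ and $p\ge4/d$. Thus
$$W\le(1+\lambda)^Ne^{-N/d^4}.$$
The weight of $\mathcal I_X\cap\mathcal I_Y$ is at most $2W$, and $\Xi_{\mathcal P}\ge1$. This proves (b). The same bound on $W$ gives
$$\mu(n_-\ge n_+/d)\le2e^{-N/d^4}.\tag{5}$$

*Divergence.* Let $1\le K\le\frac12\log d$, so that $\alpha:=\lambda q^d\ge d^{-3/2}$. Suppose the expansion converges absolutely. For $U\subseteq X$, let $\Xi_U$ be the polymer partition function in which the singletons of $U$ have weight $-\alpha$ and all other polymers have weight zero.

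The cluster expansion of $\log\Xi_U$ then converges absolutely. All its terms are nonpositive, since the Ursell function of a cluster of $n$ polymers has sign $(-1)^{n-1}$. Hence $0<\Xi_U\le e^{-\alpha|U|}$ for every $U$. Now take $U$ to be the set of vertices at distance two from $v$. Then
$$\Xi_{U\cup\{v\}}=\Xi_U-\alpha\le e^{-\alpha\binom d2}-\alpha<0,$$
a contradiction. ∎

## 4. Pinning and lifts: proof of Theorem 3

In this section $K$ is bounded below by a positive constant, and $K\le C_0\log d$. Fix an integer $M\ge2C_0+20$ and put $\delta=d^{-M}$. Implicit constants may depend on $M$, and $\widetilde O$ hides powers of $\log d$.

Write $\eta_v=\mathbf 1[v\in I]$, $\eta_U=\prod_{u\in U}\eta_u$ and $\xi_U=\prod_{u\in U}(1-\eta_u)$.

### 4.1. Conditional correlations are small

A *pinning* $\theta$ is generated as follows. Sample $I\sim\mu$. Independently, choose a set $R$ containing each vertex with probability $t$, independently. Record $R$ and $I\cap R$.

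Write $\mathbb E_\theta$ and $\operatorname{Cov}_\theta$ for expectation and covariance given $\theta$. Let $\pi(\theta)$ be the $\mu$-probability of agreeing with $\theta$ on $R$. Put
$$C(u,v)=|\operatorname{Cov}_\theta(\eta_u,\eta_v)|,\qquad m_v=\mathbb E_\theta\eta_v,\qquad a_v=dm_v,\qquad s_v=\sum_{u\in N(v)}m_u.$$

We choose $t$ by the standard pinning argument. Revealing one more variable $\eta_v$ reduces the expected conditional variance of $\eta_u$ by at least $C(u,v)^2$. By Russo's formula, $\phi(t)=\mathbb E\operatorname{Var}_\theta\eta_u$ therefore satisfies $-\phi'(t)\ge\sum_v\mathbb E\,C(u,v)^2$. Since $0\le\phi\le1$, we can fix $t\le\delta$ such that
$$\sum_v\mathbb E\,C(u,v)^2\le1/\delta.\tag{6}$$
By transitivity this holds for every $u$. Since $I\cap R$ has entropy at most $|R|$ given $R$, we also have
$$\mathbb E[-\log\pi(\theta)]\le2N\delta.\tag{7}$$

Call $u$ *clean* if $u\notin R$ and $\sum_vC(u,v)^2\le\delta^{-2}$. A given vertex fails to be clean with probability at most $2\delta$. A clean vertex has $m_u\le\lambda$.

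**Lemma 7.** Let $U\cup\{v\}$ lie in one side, with $v\notin U$ and every vertex of $U$ clean. For $F=\eta_U$ or $F=\xi_U$,
$$|\operatorname{Cov}_\theta(\eta_v,F)|\le O(\lambda^2)\sum_{u\in U}|\operatorname{Cov}_\theta(\eta_u,F)|+|U|\delta,$$
uniformly in $U$.

*Proof.* We combine an observation of Newman [10] with an iteration in the style of Simon [15]. Let $W$ lie in one side, and let $F'$ be a $\{0,1\}$-valued function of $(\eta_w)_{w\in W}$. The two functions $\sum_{w\in W}\eta_w\pm F'$ are monotone in the same direction. So for any monotone $F''$, FKG gives
$$|\operatorname{Cov}_\theta(F',F'')|\le\sum_{w\in W}|\operatorname{Cov}_\theta(\eta_w,F'')|.\tag{8}$$

Put $c(w)=|\operatorname{Cov}_\theta(\eta_w,F)|$. This vanishes on $R$. If $w\notin R\cup U$, the conditional mean of $\eta_w$ given all other variables is $p\,\xi_{N(w)}$. Hence by (8),
$$c(w)=p\,|\operatorname{Cov}_\theta(\xi_{N(w)},F)|\le K(Pc)(w).$$
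Thus $c\le c1_U+KPc$ everywhere. Iterating $r=5M$ times,
$$c(v)\le\sum_{u\in U}c(u)\sum_{j<r}K^jP^j(v,u)+K^r(P^rc)(v).$$
Only even $j\ge2$ contribute to the inner sum, which is $O(\lambda^2)$ by (G3).

By (8) again, $c(w)\le\sum_{u\in U}C(u,w)$. Cauchy–Schwarz and (G3) now bound the last term by
$$|U|K^r\sqrt{P^{2r}(v,v)}\;\delta^{-1}\le|U|\delta.\qquad∎$$

Suppose that $y$ and all its neighbours are clean. Let $U\subseteq N(y)$ and $v\in N(y)\setminus U$. Then $\mathbb E_\theta\xi_U\ge q^d\ge d^{-C_0}$. For $u\in U$ we have $|\operatorname{Cov}_\theta(\eta_u,\xi_U)|=m_u\mathbb E_\theta\xi_U$. Lemma 7 therefore gives
$$\mathbb E_\theta[\eta_v\xi_U]=\big(m_v+\widetilde O(d^{-2})\big)\mathbb E_\theta\xi_U.\tag{9}$$
Adding vertices one at a time, and using $m_y=p\,\mathbb E_\theta\xi_{N(y)}$, we obtain for all $U\subseteq N(y)$
$$\mathbb E_\theta\xi_U=\exp\Big(-\sum_{u\in U}m_u+\widetilde O(1/d)\Big),\qquad a_y=Ke^{-s_y}+\widetilde O(1/d).\tag{10}$$

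### 4.2. Interfaces are rare

Call an edge $xy$ *good* if both ends are clean and
$$|a_y-Ke^{-a_x}|\le d^{-1/4},\qquad|a_x-Ke^{-a_y}|\le d^{-1/4}.$$

**Lemma 8.** Each edge is good with probability at least $1-\sqrt\delta$.

*Proof.* Fix $a,s\in d^{-1}\mathbb Z\cap[0,K]$ with $|a-s|\ge d^{-1/3}$. For an edge $xy$ with $y\in Y$, let $E_{xy}$ be the event that $y$ and all its neighbours are clean, $a_x\in[a,a+1/d)$ and $s_y\in[s,s+1/d)$. By (G1), its probability $\varrho$ does not depend on the edge. We claim that
$$\varrho=O(d^{C_0+4}\delta).\tag{11}$$

Assume $\varrho>0$. Take $n=(d+1)\lceil d/\varrho\rceil\le4d^2/\varrho$ disjoint copies of $G$, with independent pinnings $\theta_1,\dots,\theta_n$. Split the copies into equal blocks numbered $0,\dots,d$.

*Constructing a lift.* Consider each $y\in Y$ separately, and list its neighbours as $x_1,\dots,x_d$. In block $i\ge1$, look for a copy in which $E_{x_iy}$ holds. In block $0$, look for a copy in which $E_{x_1y}$ holds. All these copies exist with probability at least $1-(d+1)e^{-d}\ge1/2$.

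When they exist, denote them by superscripts $0,\dots,d$. For each $i\ge1$, replace the edges
$$x_i^0y^0,\ \ x_i^iy^i\qquad\text{by}\qquad x_i^iy^0,\ \ x_i^0y^i .$$
Doing this for every such $y$ produces an $n$-lift $\widetilde G$.

Now sample independent sets in the original copies, independently and conditionally on their pinnings. Keep only their parts in the copies of $X$. Call a copy of a vertex of $Y$ *free* if it has no occupied neighbour. Let $\Delta$ be the number of free vertices after rewiring minus the number before.

*An upper bound on $\Delta$.* Fix the pinnings, and hence $\widetilde G$. If the samples were unconditioned, the mean of $e^{\beta\Delta}$ would be exactly $Z(\widetilde G)/Z^n$. This is at most 1 by Ruozzi's inequality. Restrict that mean to samples agreeing with the pinnings and apply Jensen's inequality. This gives
$$\beta\,\mathbb E[\Delta\mid\theta_1,\dots,\theta_n]\le-\sum_{j=1}^n\log\pi(\theta_j).\tag{12}$$

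*A lower bound on $\Delta$.* Consider a rewired $y$. By (10), the probability that $y^0$ is free changes from $e^{-s+\widetilde O(1/d)}$ to
$$\prod_{i=1}^d(1-m^i_{x_i})=e^{-a+\widetilde O(1/d)}.$$
For $i\ge1$, put $U=N(y)\setminus\{x_i\}$ and let $\mathbb E^i$ be conditional expectation in copy $i$. By (9) and (10), the probability that $y^i$ is free changes by
$$\mathbb E^i[\eta_{x_i}\xi_U]-m^0_{x_i}\mathbb E^i\xi_U=e^{-s}\big(m^i_{x_i}-m^0_{x_i}+\widetilde O(d^{-2})\big).$$
These $d$ changes sum to $e^{-s}(a-s+\widetilde O(1/d))$. With $u=s-a$, the total expected change above $y$ is therefore
$$e^{-s}\Big(e^u-1-u+\widetilde O\big((1+e^u)/d\big)\Big)\ge e^{-K}/d.$$
Here we used $e^u-1-u=\Omega(d^{-2/3}(1+e^u))$ for $|u|\ge d^{-1/3}$.

Vertices $y$ that were not rewired contribute zero. Averaging (12) over the pinnings and using (7) gives
$$\beta\cdot\frac N2\cdot\frac{e^{-K}}d\le2nN\delta.$$
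Since $n\le4d^2/\varrho$, this proves (11).

There are at most $d^3$ choices of $(a,s)$. So, except with probability $O(d^{C_0+7}\delta)=o(\sqrt\delta)$, the vertex $y$ and its neighbours are clean and $|a_x-s_y|\le2d^{-1/3}$. The same holds with $x$ and $y$ exchanged. Now apply (10). ∎

### 4.3. One phase dominates

Let $b$ be the number of edges that are not good. Then $\mathbb Eb\le dN\sqrt\delta$, so $b\le N/d^2$ with probability $1-o(1)$. We label each vertex *low*, *middle* or *high*, in two regimes.

**Regime A: $K\to\kappa\in(e,\infty)$.** Label $v$ according to which of $a_-,a_0,a_+$ is nearest to $a_v$. By compactness, the pair of values on any good edge is within $o(1)$ of a solution of (2).

**Regime B: $K\ge1000$.** Call $v$ low if $a_v\le1$, high if $a_v\ge K/3$, and middle otherwise. Across a good edge, a low vertex forces a value at least $K/e-d^{-1/4}\ge K/3$. A high vertex forces a value at most $Ke^{-K/3}+d^{-1/4}\le1$. If both ends are middle, both values lie in $(1,\log(2K)]$.

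In either regime, partition the vertices into three classes:

- $V_0$ consists of the middle vertices;
- $V_1$ consists of the low vertices of $X$ and the high vertices of $Y$;
- $V_2$ consists of the high vertices of $X$ and the low vertices of $Y$.

No good edge joins different classes. Fix a largest class. By (G2), each other class has at most $2b$ vertices. Call a vertex *typical* if it lies in the largest class and all its edges are good. At most $6b$ vertices are not typical.

Let $\mathcal E_i$ be the event that $b\le N/d^2$ and the largest class is $V_i$.

**Lemma 9.** In both regimes, $\Pr(\mathcal E_1)=\Pr(\mathcal E_2)=1/2-o(1)$.

*Proof.* The two probabilities are equal by symmetry, so it suffices to show that $\Pr(\mathcal E_0)=o(1)$.

The quantity $\log(Z\pi(\theta))$ equals the entropy of the conditional measure plus $\mathbb E_\theta|I|\log\lambda$. Bound the entropy of $I\cap X$ by subadditivity. Given $I\cap X$, each free vertex of $Y$ contributes at most $\beta\le\lambda$, and the others contribute nothing. Thus
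$$\log(Z\pi(\theta))\le\sum_{x\in X}m_x\log\frac{e\lambda}{m_x}+\lambda\sum_{y\in Y}\mathbb E_\theta\xi_{N(y)}.\tag{13}$$
Every vertex contributes at most $\lambda$, so on $\mathcal E_0$ the non-typical vertices contribute $o(N/d)$. A typical $y\in Y$ contributes $(1+\lambda)m_y$.

In regime A, put $\Psi(a)=a\log(e\kappa/a)+\kappa e^{-a}$. On $\mathcal E_0$, the right side of (13) is $(\Psi(a_0)+o(1))N/d$. On the other hand, the Gibbs variational principle, applied with an $(a/d)$-random subset of $X$, gives
$$\log Z\ge(\Psi(a)-o(1))N/d$$
for each fixed $a>0$. Since $\kappa>e$, we have $a_0>1$ and $\Psi''(a_0)=a_0-1/a_0>0$. So some $a$ satisfies $\Psi(a)>\Psi(a_0)$.

In regime B, on $\mathcal E_0$ the right side of (13) is at most
$$\big(\log(2K)\log(e^2K)+o(1)\big)N/d\le KN/(2d).$$
On the other hand, $\log Z\ge N\beta=(K-o(1))N/d$.

In both regimes, $\mathcal E_0$ therefore implies $-\log\pi(\theta)=\Omega(N/d)$. By (7), this has probability $O(d\delta)$. ∎

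**Proof of Theorem 3.** By passing to subsequences and using (5), we may assume $K\le C_0\log d$. By (6) and Cauchy–Schwarz,
$$\mathbb E\operatorname{Var}_\theta|I\cap X|\le N\sqrt{N/\delta}=o(N^2/d^2).$$
So $d|I\cap X|/N$ differs from the average of $a_x$ over $X$ by $o(1)$ in probability. The same holds for $Y$. A set of $O(N/d^2)$ vertices affects these averages by $o(1)$, because $a_v\le d$.

If $\kappa\le e$, compactness shows that every endpoint of a good edge has $a_v=a_0+o(1)$, and the claim follows. If $e<\kappa<\infty$, apply Lemma 9 in regime A. If $\kappa=\infty$, apply it in regime B. With high probability, one average is then at most $1+o(1)$ and the other is at least $K/3-o(1)$. ∎

## 5. The expansion: proof of Theorem 1

Assume $1/d\le\lambda\le\Lambda$. Implicit constants may now depend on $\Lambda$ and on the fixed orders and set sizes involved. Define
$$\nu_z(A)=\frac{z^{|A|}q^{|N(A)|}}{\Xi(z)},\qquad \rho_z(S)=\nu_z\{A:S\subseteq A\}.$$
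The measure $\nu_\lambda$ is the law of $I\cap X$. By transitivity,
$$z\,\Xi'(z)/\Xi(z)=N\rho_z(\{x\}).\tag{14}$$

### 5.1. Equations for the correlation functions

Removing $S$ from a configuration containing it gives
$$\rho_z(S)=z^{|S|}q^{|N(S)|}\,\mathbb E_{\nu_z}F_S,\qquad F_S(A)=\mathbf 1[A\cap S=\varnothing]\,(1+\lambda)^{|N(S)\cap N(A)|}.$$
For $U$ disjoint from $A$, put
$$\nabla_UF_S(A)=\sum_{U'\subseteq U}(-1)^{|U\setminus U'|}F_S(A\cup U'),\qquad \widehat F_S(U)=\nabla_UF_S(\varnothing).$$
Möbius inversion gives $F_S(A)=\sum_{U\subseteq A}\widehat F_S(U)$. Hence
$$\rho_z(S)=z^{|S|}q^{|N(S)|}\sum_U\widehat F_S(U)\rho_z(U).\tag{15}$$
By (G1), $q^{|N(S)|}=O(q^{d|S|})$ when $|S|$ is fixed.

**Lemma 10.** For fixed $|S|$ and $i$, there are numbers $b_S(U)$, indexed by the $i$-sets $U$, such that
$$|\nabla_UF_S(A)|\le F_S(A)\,b_S(U)\ \text{ whenever }A\cap U=\varnothing,\qquad\sum_{|U|=i}b_S(U)=O((Kd)^i).$$

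*Proof.* Put $U_0=U\setminus S$. Only subsets $U'\subseteq U_0$ contribute to $\nabla_UF_S(A)$. For these,
$$F_S(A\cup U')=F_S(A)\sum_{T\subseteq(N(S)\cap N(U'))\setminus N(A)}\lambda^{|T|}.$$
Every $T$ here lies in $N(S)\cap N(U_0)$, which has bounded size by (G1). In the alternating sum over $U'$, the contribution of $T$ cancels unless $U_0\subseteq N(T)$.

We may therefore take $b_S(U)=O(\lambda^t)$, where $t\le i$ is the least size of a set $T\subseteq N(S)$ with $U_0\subseteq N(T)$. If no such set exists, take $b_S(U)=0$. Choosing first $T$ and then $U\subseteq S\cup N(T)$ shows that $O(d^{t+i})$ sets $U$ have a given value of $t$. The sum is thus $O(\sum_{t\le i}K^td^i)=O((Kd)^i)$. ∎

The Taylor series of $\rho_z(S)$ at $z=0$ starts in degree $|S|$. Comparing coefficients in (15) and inducting on $j$ gives
$$[z^j]\rho_z(S)=O\big(q^{dj}(Kd)^{j-|S|}\big).$$
By (14),
$$|L_j|=O\big(N\lambda K^{2j-2}q^{dj}\big).\tag{16}$$

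We also need a truncated form of (15). Order $X$, and in the Möbius expansion of $F_S(A)$ group the sets of size at least $n$ by their $n$ largest elements. The group belonging to an $n$-set $U\subseteq A$ sums to $\nabla_UF_S(A')$, where $A'=\{x\in A:x<\min U\}$. Since $q^{|N(S)|}F_S\le1$, Lemma 10 yields
$$\rho_z(S)=z^{|S|}q^{|N(S)|}\sum_{|U|<n}\widehat F_S(U)\rho_z(U)+O\Big(z^{|S|}(Kd)^n\max_{|U|=n}\rho_z(U)\Big).\tag{17}$$

### 5.2. The two outer ranges

Suppose $1\le K\le1000$. Then $0\le\log\Xi(\lambda)\le N\lambda$, and $L_j=O(N\lambda)$ by (16). The asserted error bound has order $N\lambda$, so the theorem holds.

Suppose $K\ge C_0\log d$, and put $n=32(k+2)$. By (G1), every polymer has $|N(A)|\ge\frac d2\min(|A|,n)$. By Lemma 4, every cluster of size at least $n$ then has $\sum_{A\in\Gamma}\tau(A)\ge dn/4$. By (4), these clusters have total absolute weight at most
$$Nq^{d(k+2)}\le N\lambda q^{d(k+1)}.$$
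The terms $L_j$ with $k<j<n$ are bounded by (16). Theorem 2(b) completes this case.

### 5.3. The range $1000\le K\le C_0\log d$

Put $h=N^{-1/2}$, $c=\min(1/3,1/(4C_0))$ and $\sigma=\lambda e^{-cK}$. Note that $\sigma\ge d^{-5/4}\ge\lambda^2$.

**Lemma 11.** For fixed $s\ge1$, every $s$-set $U\subseteq X$, and $0<z\le\lambda e^{-h}$, we have $\rho_z(U)=O(\sigma^s)$.

*Proof.* Apply Section 4 in regime B, choosing $M$ to satisfy $M\ge4s+2$ as well. On $\mathcal E_1$, every typical $x\in X$ has
$$m_x\le\lambda e^{-K/3}+d^{-5/4}\le2\sigma.$$
For $u\in W$ we have $|\operatorname{Cov}_\theta(\eta_u,\eta_W)|\le\mathbb E_\theta\eta_W$. Lemma 7 and induction on $|W|$ therefore show that $\mathbb E_\theta\eta_W=O(\sigma^s)$ for every $s$-set $W\subseteq X$ of typical vertices.

Let $\gamma$ be a uniformly random automorphism preserving $X$, and define $\Phi(A)=\Pr_\gamma(\gamma U\subseteq A)$. The set $\gamma U$ contains a non-typical vertex with probability at most $6sb/N$. Hence
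$$\mathbb E\big[\Phi(I\cap X)1_{\mathcal E_1}\big]=O(\sigma^s+d\sqrt\delta)=O(\sigma^s).$$
By Lemma 9 and Markov's inequality, $\nu_\lambda(\Phi\le C'\sigma^s)\ge1/4$ for some constant $C'$.

Put $J=hN/s$, and let $\widetilde\nu$ be the probability measure proportional to $e^{-J\Phi}\nu_\lambda$. Jensen's inequality gives
$$\exp(J\,\mathbb E_{\widetilde\nu}\Phi)\le\mathbb E_{\widetilde\nu}e^{J\Phi}=\big(\mathbb E_{\nu_\lambda}e^{-J\Phi}\big)^{-1}\le4e^{JC'\sigma^s}.$$

Adding one vertex increases $\Phi$ by at most $s/N$. The density of $\widetilde\nu$ with respect to $\nu_z$ is proportional to $(\lambda/z)^{|A|}e^{-J\Phi(A)}$, so it is increasing. The measure $\nu_z$ is log-supermodular, because $|N(A)|$ is submodular. By symmetry and FKG,
$$\rho_z(U)=\mathbb E_{\nu_z}\Phi\le\mathbb E_{\widetilde\nu}\Phi\le C'\sigma^s+O(N^{-1/2})=O(\sigma^s).\qquad∎$$

Put $\zeta=K^2q^d=O(1)$. For nonempty $S$ and $\ell\ge0$, let $r_\ell(S)$ be $\rho_z(S)$ minus its Taylor polynomial of degree $|S|+\ell-1$. In particular, $r_0(S)=\rho_z(S)$. We claim that, uniformly for $0<z\le\lambda e^{-h}$,
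$$r_\ell(S)=O\big((zq^d)^{|S|}\zeta^\ell\big).\tag{18}$$

We induct on $\ell$, for all fixed sizes $|S|$ simultaneously. By Lemma 11, the error in (17) is $O(z^{|S|}(K^2e^{-cK})^n)$. Since $q^d\ge e^{-K}$, a sufficiently large fixed $n>\ell$ makes this error $O((zq^d)^{|S|}\zeta^\ell)$.

For $\ell=0$, Lemmas 10 and 11 bound the sum in (17) by $O(\sum_{i<n}(K^2e^{-cK})^i)=O(1)$. This proves (18) in that case.

For $\ell\ge1$, subtract from (17) the Taylor polynomial computed from (15). Apart from the error just estimated, this leaves
$$z^{|S|}q^{|N(S)|}\sum_{1\le|U|<n}\widehat F_S(U)\,r_{\max(\ell-|U|,0)}(U).$$
By induction and Lemma 10, the sets of size $i$ contribute
$$O\big((Kd)^i(\lambda q^d)^i\zeta^{\max(\ell-i,0)}\big)=O(\zeta^\ell)$$
to the sum. This proves (18).

Apply (18) with $S=\{x\}$ and $\ell=k$, and integrate (14):
$$\log\Xi(\lambda e^{-h})=\sum_{j=1}^ke^{-jh}L_j+O(N\lambda q^d\zeta^k).$$
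We have $0\le\log\Xi(\lambda)-\log\Xi(\lambda e^{-h})\le hN=\sqrt N$. By (16), replacing each $e^{-jh}$ by $1$ also costs $O(\sqrt N)$. Since $N\lambda q^d\zeta^k\ge Nd^{-O(1)}$ in this range, these errors and the constant $\log2$ are absorbed. As $Z=(1+\lambda)^N\Xi(\lambda)$, Theorem 1 follows. ∎
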